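\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\numberwithin{equation}{section}

\begin{document}

\title[Ricci-flat manifolds of infinite topological type]
{Ricci-flat manifolds of Euclidean volume growth and infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete Ricci-flat $5$-manifold with Euclidean volume growth, bounded curvature, and infinitely generated homology. Thus Euclidean volume growth forces a complete Ricci-flat $n$-manifold to have finite topological type exactly when $n\le 4$.
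\end{abstract}

\maketitle

\section{Introduction}

Consider a complete, connected Riemannian $n$-manifold with nonnegative Ricci curvature. By the Bishop--Gromov theorem, the ratio $R^{-n}\operatorname{Vol}B(p,R)$ is nonincreasing in $R$. If its limit at infinity is positive, the manifold has {\it Euclidean volume growth}. Ricci-flat manifolds with this property are the smooth models for singularity formation in noncollapsed sequences of Einstein metrics. A manifold has {\it finite topological type} if it is homeomorphic to the interior of a compact manifold with boundary.

Neither Ricci-flatness nor Euclidean volume growth is enough by itself to ensure finite type. Anderson, Kronheimer, and LeBrun \cite{AKL} found complete Ricci-flat $4$-manifolds of infinite type, with less than Euclidean growth. Menguy \cite{Menguy} found examples of infinite type with Euclidean growth and positive Ricci curvature. It is natural to ask whether the two conditions together imply finite type. They do if the curvature decays quadratically \cite{ShaShen}. They also do in dimension $4$, where Cheeger and Naber \cite{CN}, using the work of Bando, Kasue, and Nakajima \cite{BKN}, proved that such a manifold is asymptotically locally Euclidean (ALE). In dimension $5$, Huang and Ozuch \cite{HO} recently proved that a tangent cone at infinity that splits off a line is the only one. As far as we know, the topological question has not been answered in the literature for any $n\ge5$.

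We show here that the answer is negative in all of these dimensions.

\begin{bigtheorem}\label{thm:main}
There is a complete Ricci-flat $5$-manifold $(\widetilde M,g)$ with the following properties:
\begin{enumerate}
\item[(a)] $g$ has Euclidean volume growth and bounded curvature.
\item[(b)] $H_2(\widetilde M;\Z/2)$ is infinite-dimensional.
\item[(c)] $\Z$ acts freely and properly on $\widetilde M$ by isometries.
\end{enumerate}
Consequently, complete Ricci-flat $n$-manifolds of Euclidean volume growth and infinite topological type exist if and only if $n\ge5$.
\end{bigtheorem}

\noindent{\it Remark.} Each period of the action contributes a new homology class. Rescaling $g$ therefore gives Ricci-flat unit balls of dimension $5$, with a uniform lower volume bound, whose second homology with $\Z/2$ coefficients has arbitrarily large dimension.

The metric is obtained by gluing. We start from $X\times\R$, where $X$ is the Gibbons--Hawking space of a large number of points equally spaced on a circle. This product is a fibration over $\R^3\times\R$ by short circles. We insert Taub--NUT metrics along a periodic sequence of loops in the base, and these create the topology. The loops push $X$ to expand, which by itself obstructs a periodic solution. To cancel the obstruction, we divide by the antipodal map of $\R^3$ and insert along its fixed line an Atiyah--Hitchin metric whose orientation is {\it opposite} to that of $X$. Because that metric has negative mass, it contributes with the other sign.

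Taub--NUT and Atiyah--Hitchin metrics were glued into Gibbons--Hawking spaces, with compatible orientations, by Sen \cite{Sen}, Foscolo \cite{Foscolo}, and Schroers and Singer \cite{SS}. Obstructions caused by opposite orientations were studied by Brendle and Kapouleas \cite{BK}. Closed Taub--NUT loops occur in the work of Dowker, Gauntlett, Gibbons, and Horowitz \cite{DGGH}. Near the circle of points, $X$ resembles the Ooguri--Vafa metric used in \cite{GW}.

There are four steps in the proof. We first build an approximate solution depending on two parameters, the radius of the loops and their spacing. Next we study the Einstein equation in the linearized harmonic map gauge \cite{DeTurck,Biquard}. Near the circle of points, solutions in this gauge are too large for a perturbation argument; we show that the large part is a Lie derivative and subtract it. We then solve the equation modulo a two-dimensional space of obstructions. Finally, we compute the obstructions to leading order and choose the parameters so that they vanish.

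The construction needs a large number of points, so the asymptotic volume ratio of $g$ is small. It gives no information about volume ratios above a given threshold, or about K\"ahler metrics.

\section{Hyperk\"ahler models}\label{sec:models}

Let $V$ be a positive harmonic function on an open subset of $\R^3$, and let $\theta$ be a connection form on a circle bundle over it, with $d\theta=*dV$. The {\it Gibbons--Hawking metric} \cite{GH}
\[
g_V=V|dx|^2+V^{-1}\theta^2
\]
is hyperk\"ahler, with K\"ahler forms $\omega_i=dx_i\wedge\theta+V{*dx_i}$ and complex structures $I_i$. We write $K$ for the vertical field with $\theta(K)=1$. If $\theta$ has period $4\pi\eps$, the metric extends smoothly over each pole $\eps/|x-p|$ of $V$ by the addition of one point, called a {\it nut}.

The Taub--NUT manifold is the case $V=1+1/|x|$, with period $4\pi$. On the bundle belonging to $V=1-4/|x|$ and the same period, $O(3)$ acts, multiplying $\theta$ by the determinant. The Atiyah--Hitchin manifold is a complete hyperk\"ahler $4$-manifold with an isometric action of $SO(3)$. Its end is equivariantly identified with the quotient of this bundle by $-1\in O(3)$, and its metric $g_{AH}$ differs there from $g_V$ by a tensor decaying exponentially with all derivatives \cite{AH,GM}; see also \cite[Section 3]{Foscolo}. The space of $L^2$ harmonic $2$-forms has dimension one on the Taub--NUT manifold, and is zero on the Atiyah--Hitchin manifold \cite{Hitchin,HHM}. (We do not pass to the double cover of the latter.)

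Let $L$ be the Lichnerowicz Laplacian on symmetric $2$-tensors, with leading term $\nabla^*\nabla$. Suppose $X$ is a hyperk\"ahler $4$-manifold, and let $y$ be the last coordinate on $X\times\R$. A symmetric $2$-tensor $h$ on the product is the sum of a trace-free tensor tangent to $X$ and an orthogonal remainder $h'$. By means of the $\omega_i$, the first summand is identified with a triple of anti-self-dual forms $\Omega_i$, on which the Lichnerowicz Laplacian of $X$ acts as the Hodge Laplacian. Therefore
\begin{equation}\label{eq:weitz}
L=\cD^*\cD,\qquad \cD h=(\nabla_yh,Dh),\qquad
Dh=(c\,d\Omega_1,c\,d\Omega_2,c\,d\Omega_3,\nabla^Xh'),
\end{equation}
where $d$ is taken along $X$ and $c>0$ is a universal constant. For a vector field $Y$ on $X$, the triple belonging to $\Lie_Yg$ is, up to a universal factor, the anti-self-dual part of $\Lie_Y\omega_i=d(I_iY)^\flat$.

On a Gibbons--Hawking space, a circle-invariant anti-self-dual form can be written $\Omega=\alpha\wedge\theta-V{*\alpha}$ for a $1$-form $\alpha$ on the base. With Euclidean operations on the right, we have
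\begin{equation}\label{eq:alpha}
|\Omega|^2=2|\alpha|^2,\qquad
V|d\Omega|^2=|d\alpha|^2+|\Div\alpha+2\la d\log V,\alpha\ra|^2.
\end{equation}
If $u=u(x)$ satisfies $\Delta_{g_V}u=4\kappa$ for a constant $\kappa$, the $1$-forms belonging to $\nabla^2u-\kappa g_V$ are a universal multiple of
\begin{equation}\label{eq:hess}
\alpha_i=d(V^{-1}\partial_iu-2\kappa x_i).
\end{equation}
In particular $D(\nabla^2u-\kappa g_V)=0$.

\begin{lemma}\label{lem:model}
Let $X$ be the Taub--NUT or the Atiyah--Hitchin manifold, and let $\varrho$ be one plus the distance to a point. Let $\chi_X\ge0$ be a smooth compactly supported function, not identically zero. Every compactly supported section $h$ of $S^2(T^*X\oplus\R\,dy)$ satisfies
\[
\int_X|\nabla h|^2+\varrho^{-2}|h|^2\le C\int_X|Dh|^2+C\sum_{i=1}^3\Bigl(\int_X\la h,\chi_X\nabla^2x_i\ra\Bigr)^2,
\]
where the sum is omitted in the Atiyah--Hitchin case.
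\end{lemma}

\begin{proof}
Hardy's inequality in $\R^3$ gives $\int\varrho^{-2}|h|^2\le C\int|\nabla h|^2$. Since $|\Rm|\le C\varrho^{-3}$, the form $\int|Dh|^2$ is a compact perturbation of $\int|\nabla h|^2$ on the completion. It thus suffices to show that the right side vanishes there only for $h=0$.

If $Dh=0$, then $h'=0$, and each $\Omega_i$ is closed. Interior estimates give $|\Omega_i|\le C\varrho^{-1/2}$. The refined Kato inequality $|\nabla\Omega_i|^2\ge\frac32|\nabla|\Omega_i||^2$ \cite{Seaman} shows that $|\Omega_i|^{1/2}$ is a subsolution of $\Delta+C\varrho^{-3}$. On the end, compare it with the supersolutions $C|x|^{-7/8}+\tau|x|^{-1/8}$ and let $\tau\to0$. This gives $|\Omega_i|\le C\varrho^{-7/4}$, so $\Omega_i\in L^2$. Hence $h=0$ in the Atiyah--Hitchin case. In the Taub--NUT case $h$ lies in a three-dimensional space, which by \eqref{eq:hess} is spanned by the $\nabla^2x_i$, and the vanishing of the sum forces $h=0$.
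\end{proof}

\section{An approximate solution}\label{sec:approx}

Let $N$ be a large even integer, $\eps=1/N$, and $\Lambda=\log N$. Let $\Sigma$ be the unit circle in the plane $x_3=0$, and let $p_0=(1,0,0),p_1,\dots,p_{N-1}$ be equally spaced on it. Put
\[
V_N=\sum_l\frac{\eps}{|x-p_l|},\qquad V=V_N+\frac{4\eps}{|x|},\qquad
V_\infty=\frac1{2\pi}\int_\Sigma\frac{|dp|}{|x-p|}.
\]
Note that $V_N(0)=V_\infty(0)=1$. Let $s$ and $t$ be the Euclidean distances to $\Sigma$ and to $\{p_l\}$. Comparing sums with integrals, we find that near $\Sigma$
\begin{equation}\label{eq:V}
V\asymp\eps/t+|\log(s+\eps)|,\qquad t|dV|\le C(\eps/t+1).
\end{equation}

For $0<a<1$ define
\[
v=v(a)=V_\infty(a,0,0)=\sum_{m\ge0}\binom{2m}{m}^2\Bigl(\frac a4\Bigr)^{2m},
\qquad F(a)=\frac{2\pi a}{\sqrt{v(a)}}.
\]
The coefficients of $v$ are positive and $v$ is unbounded, so $av'/v$ increases strictly from $0$ to $\infty$. Hence $F'$ has a single zero $a_*$, where it changes sign. Set $T_*=3F(a_*)/16$. Our parameters $(a,T)$ range over the rectangle
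\[
\mathcal R=[a_*-a_0,a_*+a_0]\times[T_*/2,2T_*],
\]
where $a_0>0$ is small and independent of $N$. All constants below are independent of $N$ and of $(a,T)$, and all statements are for sufficiently large $N$.

Let $\gamma\subset\R^3\times\R$ be the loop $\{|x|=a,\ x_3=y=0\}$. For $|y|\le T/2$ put
\[
\xi=\bigl(\sqrt v\,(|x|-a),\ \sqrt v\,x_3,\ y\bigr),\qquad r=|\xi|.
\]
Together with the angle $\phi$ about the $x_3$-axis, $\xi$ gives coordinates near $\gamma$. Fix $r_0<T_*/16$ so small that the sets $\{|x|\le4r_0\}$, $\{r\le4r_0\}$, and $\{s\le4r_0\}$ lie over disjoint intervals of values of $|x|$. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Let $\Phi$ be the pullback of the area form of $S^2$ by $\xi'/|\xi'|$, where
\[
\xi'=\bigl(\xi_1,\ \chi(|(\xi_1,\xi_3)|/r_0)\,\xi_2,\ \xi_3\bigr).
\]
This closed form is smooth off $\gamma$, vanishes where $|(\xi_1,\xi_3)|\ge2r_0$, and is odd under each of the reflections $x_3\mapsto-x_3$ and $y\mapsto-y$. We extend all these objects $T$-periodically in $y$.

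Remove from $\R^3\times\R$ the lines $\{p_l\}\times\R$, the {\it axis} $\{0\}\times\R$, and the translates of $\gamma$. What remains is simply connected, and its second homology is generated by linking spheres. It therefore carries a circle bundle $P$ with a connection form $\Theta$ of period $4\pi\eps$ such that
\[
d\Theta=*dV+\eps\Phi .
\]
Define
\begin{gather*}
U=V-\frac{8\eps\chi(|x|/r_0)}{|x|},\qquad H=1+\frac{\eps\chi(r/r_0)}{\sqrt v\,r},\\
g'=dy^2+U|dx|^2+(H-1)|d\xi|^2+(UH)^{-1}\Theta^2 .
\end{gather*}
In the {\it outer region} $|x|\ge1-4r_0$, this is the product metric $dy^2+g_V$, and we complete it by adding the nuts. We call the loop and the axis the {\it strings}, and modify $g'$ near them as follows.

For $r\le r_0$, let $A$ be the primitive of $*dV$ obtained by radial integration in $\xi$, so that $|A|\le Cr$. Then $d(\Theta-A)=\eps\Phi$, and
\[
g_\gamma=va^2d\phi^2+H|d\xi|^2+(vH)^{-1}(\Theta-A)^2
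\]
is locally the product of a line with a Taub--NUT metric of size $\eps/\sqrt v$. We add its circle of nuts, and replace $g'$ by $g_\gamma+(1-\chi(r/\eps))(g'-g_\gamma)$.

For $|x|\le r_0$, let $A$ instead be the radial primitive of $*dV_N$, and put $U_0=1-4\eps/|x|$. Then $d(A-\Theta)=*dU_0$, so
\[
g''=dy^2+U_0|dx|^2+U_0^{-1}(\Theta-A)^2
\]
is the asymptotic model of $g_{\mathrm{ax}}=dy^2+\eps^2g_{AH}$. (The change of sign of the connection is the reversal of orientation.) With $R$ a large constant, we replace $g'$ by $g_{\mathrm{ax}}+(1-\chi(|x|/R\eps))(g'-g'')$, and cut off the exponentially small tensor $g_{\mathrm{ax}}-g''$ in the region $r_0/2\le|x|\le r_0$.

Let $\Gamma$ be the group generated by $y\mapsto y+T$, the rotation through $2\pi/N$ about the $x_3$-axis, and
\[
\iota(x,y)=(-x,y),\qquad\sigma(x,y)=(x_1,-x_2,x_3,-y).
\]
Each element multiplies $d\Theta$ by the determinant of its action on $\R^3$. It thus has a lift to $P$ that multiplies $\Theta$ by the same sign, unique up to a constant rotation of the fibers. We take the lift that agrees near the axis with the $O(3)$ action of Section \ref{sec:models}. This defines an isometric action of $\Gamma$.

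Now discard the part of $P$ over $|x|<R\eps$, divide by the free involution $\iota$, and fill in the core of $g_{\mathrm{ax}}$. The result is a complete Riemannian manifold $(\widetilde M,g_0)$. Let $M$ be its quotient by the translations. From now on, tensor fields on $M$ are understood to be $\Gamma$-invariant. Away from the axis we describe them by their lifts to $P$.

Let $\varrho$ be a smooth invariant function comparable to $\eps+r$ near the loop, to $\eps+|x|$ near the axis (and to $\eps$ on its core), to $\eps\Lambda^{-1/2}+t\sqrt V$ in the outer region, and to $1$ elsewhere. We write $u=O(f)$ if $|\nabla^ju|\le C_jf\varrho^{-j}$ for all $j\ge0$, and we arrange that $\varrho=O(\varrho)$. Then $\Rm(g_0)=O(\varrho^{-2})$. In the outer region this follows from the derivative estimates for positive harmonic functions when $t\ge\eps/\Lambda$, and from the following fact when $t\le\eps/\Lambda$. On $\{t\le\eps\Lambda^{-1/3}\}$ we have $V=\eps/t+(1+o(1))\Lambda/\pi$, so $g_V$ is $o(1)$-close there, in every scale-invariant $C^k$ norm, to a Taub--NUT metric of size comparable to $\eps\Lambda^{-1/2}$.

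Near a string, with $g_{\mathrm{mod}}$ denoting $g_\gamma$ or $g_{\mathrm{ax}}$, the formulas give
\begin{equation}\label{eq:mod}
g_0=g_{\mathrm{mod}}+O(\varrho).
\end{equation}
Outside the cores of the strings, in suitable trivializations over balls of radius comparable to $\varrho$, they give
\begin{equation}\label{eq:bg}
g_0=dy^2+g_V+O(\eps/\varrho).
\end{equation}

\begin{lemma}\label{lem:ric}
$\Ric(g_0)$ vanishes in the outer region and is $O(\eps\varrho^{-2})$ elsewhere.
\end{lemma}

\begin{proof}
By \eqref{eq:mod} and \eqref{eq:bg}, we need only consider a ball near a string on which $\eps\ll\varrho\ll1$. There, in the coordinates above, $g_0=e+b_1+b_2+O(\eps)$. Here $e$ is flat, $e+b_1$ is the Gibbons--Hawking product for $V$ (for $V_N$ near the axis), $e+b_2=g_{\mathrm{mod}}$, $b_1=O(\varrho)$, and $b_2=O(\eps/\varrho)$. The three metrics $e$, $e+b_1$, $e+b_2$ are Ricci-flat. So $\Ric(e+b_1+b_2)$ is a mixed second difference, and is $O(\varrho^{-2}\cdot\varrho\cdot\eps/\varrho)$.
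\end{proof}

\begin{lemma}\label{lem:top}
$H_2(\widetilde M;\Z/2)$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Choose a smooth odd function $\varphi(x_1,x_2)$, supported near $\Sigma$, that is nonzero at every $p_l$ and nonpositive on the positive $x_1$-axis. For $m\in\Z$, the surface
\[
\{y=mT,\ x_1^2+x_2^2\ge a^2,\ x_3=\varphi(x_1,x_2)\}
\]
is $\iota$-invariant and misses all the lines, and its boundary is a loop over which the circles collapse. Its preimage descends to a properly embedded $3$-manifold $D_m\subset\widetilde M$ without boundary.

Take the semicircle from $(a,0,0)$ to $p_0$ in the half-plane $\{x_2=0,\ x_3\ge0,\ y=mT\}$. Its preimage is a $2$-sphere, which projects to a sphere $S_m\subset\widetilde M$. This sphere misses $D_{m'}$ for $m'\ne m$, and meets $D_m$ in one point, on the loop. The intersection is transverse, because distinct directions at the origin of $\R^3$ lift to distinct complex lines at a nut. Hence $S_m\cdot D_{m'}=\delta_{mm'}$ modulo $2$, and the classes $[S_m]$ are independent.
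\end{proof}

\section{Weighted Sobolev spaces}

Integrals over $M$ and over its slices $y=\text{const}$ will be taken with respect to $\eps^{-1}$ times the Riemannian measure of $g_0$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the resulting $L^2$ norm and inner product; a set in the subscript restricts the domain. Near a string, the set $\{\varrho\le\tau\}$ has measure at most $C\tau^3$.

Many of our estimates lose an arbitrarily small power of $\eps$. We write $f_1\lessapprox f_2$ if for each $\delta>0$ we have $f_1\le C_\delta\eps^{-\delta}f_2$ for large $N$.

Let $\beta\in(0,1/4)$ be a constant, to be fixed in Theorem \ref{thm:linear}. Let $w\ge1$ be an invariant weight that equals $1$ outside the $r_0$-neighborhoods of the strings and is comparable to $\varrho^{-\beta}$ inside them. We choose it constant on $\{r\le\eps\}$, with $|\nabla w|\le C\beta w/\varrho$. Put
\[
\|u\|_E^2=\|\nabla u\|^2+\|u/\varrho\|^2,\qquad
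\|u\|_{k,\nu}^2=\sum_{j=0}^k\|w\varrho^{j+\nu-1}\nabla^ju\|^2 .
\]
For $0<\delta\le1/2$ we also use the weight $\varpi=(s+\eps)^\delta$ near $\Sigma$.

\begin{lemma}\label{lem:hardy}
\begin{enumerate}
\item[(a)] If $u$ is a function on $\R^3$ supported in $\{s\le4r_0\}$, then
\[
\int\varpi^2t^{-2}u^2\,dx\le C_\delta\int\varpi^2|du|^2\,dx.
\]
\item[(b)] If $u$ is a tensor field with $\|u\|_E<\infty$, then $\|u/\varrho\|\lessapprox\|\nabla u\|$. If a fixed neighborhood of $\{s=0\}$ is omitted on the left, the inequality holds with a uniform constant.
\item[(c)] $\sup\varrho^\nu|u|\le C\eps^{\beta-1}\|u\|_{3,\nu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a plane normal to $\Sigma$, the field $(s+\eps)^{2\delta-2}s\partial_s$ has divergence at least $2\delta(s+\eps)^{2\delta-2}$. Integration by parts gives (a) with $s+\eps$ in place of $t$. These two functions are comparable outside the balls $\{t\le\eps\}$, and in each ball we use the inequality $\int t^{-2}u^2\le C\int|du|^2+\eps^{-2}u^2$.

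For (b), Kato's inequality reduces us to functions. Away from the strings we may replace a function by its quadratic mean over the fibers. In the outer region the two integrands are then comparable to $V\varrho^{-2}u^2\le Ct^{-2}u^2$ and $|d_xu|^2+V(\partial_yu)^2$, with respect to $dx\,dy$. Hardy's inequality on $\{|x|\ge2\}$ and the Poincar\'e inequality give the estimate outside fixed neighborhoods of $\Sigma$ and of the strings. We cut off, and use Hardy's inequality on the models near the strings and (a) near $\Sigma$.

For (c), lift to the tangent space by the exponential map. The curvature bounds show that $|u|^2$ is bounded by the mean of $C\sum_{j\le3}\varrho^{2j}|\nabla^ju|^2$ over a ball of radius $c\varrho$. Away from $\Sigma$ this ball has measure at least $c\varrho^4$, so $\varrho^\nu|u|\le C(w\varrho)^{-1}\|u\|_{3,\nu}$. Near $\Sigma$ its measure is $\gtrapprox\varrho^4$, and it has $\gtrapprox\varrho^{-1}$ disjoint rotates. There $\varrho^\nu|u|\lessapprox\eps^{-1/2}\|u\|_{3,\nu}$.
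\end{proof}

\section{A gauge normalization near the circle}

In this section we work in the tube $\cT=\{s\le4r_0\}$, where $g_0$ is locally the product $dy^2+g_V$. Define
\[
Y_1=x_1\nabla x_1+x_2\nabla x_2-2x_3\nabla x_3,\qquad Y_2=I_3Y_1,\qquad e_j=\Lie_{Y_j}g_0 .
\]
Both fields are invariant under the rotations and $\iota$. Under $\sigma$, $Y_1$ is even and $Y_2$ is odd. Since $Y_1$ is the gradient of a harmonic function, $\nabla^*\nabla Y_j=0$ and $\Div Y_j=0$. Also $De_j=0$: for $j=1$ this is \eqref{eq:hess}, and if $(\Omega_i)$ is the triple of $e_1$, then that of $e_2$ is $\pm(\Omega_2,-\Omega_1,0)$. We have $Y_j=O(1)$, so Caccioppoli's inequality bounds the $L^2$ norm of $e_j$ on each slice of $\cT$ uniformly. Moreover,
\begin{equation}\label{eq:e}
\begin{aligned}
e_1&=2(x_1\nabla^2x_1+x_2\nabla^2x_2-2x_3\nabla^2x_3)+O(1),\\
e_2&=\pm2(x_1\nabla^2x_2-x_2\nabla^2x_1)+O(1).
\end{aligned}
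\end{equation}
By \eqref{eq:hess}, the $\nabla^2x_i$ are pointwise orthogonal, with length a constant multiple of the Euclidean length of $d(1/V)$. Thus $e_j$ has size $1/\eps$ at the nuts. We will show that these tensors are the only obstacle to a good estimate for $\cD$.

Let $k_j=\chi(\Lambda t/\eps)e_j$, and let $(\cdot,\cdot)$ denote the inner product on a slice. Then $(e_j,k_j)\asymp\Lambda^{-2}$, while $(e_1,k_2)=(e_2,k_1)=0$ by reflection in $x_2$. Define
\[
\ell_j(h)=(h,k_j)/(e_j,k_j),\qquad\ell=(\ell_1,\ell_2).
\]
The next two lemmas concern tensors along one slice of $\cT$, invariant under the rotations and $\iota$, and all norms in them are taken on that slice.

\begin{lemma}\label{lem:ring}
For each $\delta\in(0,1/2]$ there is $s_\delta>0$ such that, if $h$ vanishes at $s=4r_0$ and $\ell(h)=0$, then
\[
\|\varpi h/\varrho\|\le C_\delta\bigl(\|Dh\|+\|h\|_{s\ge s_\delta}\bigr).
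\]
\end{lemma}

\begin{proof}
The part $h'$ is controlled by Lemma \ref{lem:hardy}(a). We decompose the rest into Fourier modes for the circle action. If $\Lie_K\Omega=\sqrt{-1}\,m\Omega/2\eps$ with $m\ne0$, then Cartan's formula and $|d^*\Omega|=|d\Omega|$ give
\[
\frac{|m|}{2\eps}\|\Omega\|^2=\bigl|(i_K\Omega,d^*\Omega)+(i_Kd\Omega,\Omega)\bigr|\le C\|\Omega\|\,\|d\Omega\|.
\]
Since $\eps\varpi/\varrho\le C_\delta$, these modes satisfy the estimate. They do not contribute to $\ell$, so we may assume that $h$ is circle-invariant and $h'=0$.

Let $\eta_0$ be a logarithmic cutoff, equal to $1$ for $t\le\eps\Lambda^{-2/3}$ and to $0$ for $t\ge\eps\Lambda^{-1/3}$, with $\varrho|\nabla\eta_0|=o(1)$. On its support the metric is $o(1)$-close to Taub--NUT. Near each nut, $\eta_0h$ is orthogonal to $k_1$ and $k_2$. It is also orthogonal to $\chi(\Lambda t/\eps)\nabla^2x_3$, since $N$ is even and so $\Gamma$ contains the reflection in $x_3$. By \eqref{eq:e} and Lemma \ref{lem:model},
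\begin{equation}\label{eq:inner}
\|\varpi\eta_0h/\varrho\|\le C\|\varpi D(\eta_0h)\|.
\end{equation}

Let $\alpha$ be one of the $1$-forms of $(1-\eta_0)h$. The weight $\varpi^2$ belongs to the Muckenhoupt class $A_2(\R^3)$, uniformly in $\eps$. The Riesz transforms are therefore bounded on $L^2(\varpi^2dx)$ \cite{CF}, and with Lemma \ref{lem:hardy}(a) this gives
\[
\int\varpi^2t^{-2}|\alpha|^2dx\le C_\delta\int\varpi^2\bigl(|d\alpha|^2+|\Div\alpha|^2\bigr)dx .
\]
On the support of $1-\eta_0$ we have $\varrho\asymp t\sqrt V$, and \eqref{eq:V} gives $t|d\log V|\le C\kappa$, where $\kappa=\Lambda^{-1/3}+|\log(s+\eps)|^{-1}$. Using \eqref{eq:alpha} and adding \eqref{eq:inner}, we obtain
\[
\|\varpi h/\varrho\|\le C_\delta\bigl(\|Dh\|+\|(\kappa+o(1))\varpi h/\varrho\|\bigr).
\]
If $s_\delta$ is small, the part of the last term coming from $\{s\le s_\delta\}$ can be absorbed on the left.
\end{proof}

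\begin{lemma}\label{lem:L2}
There is $s_*\in(0,r_0)$ such that every $h$ satisfies
\[
\|h\|\le C\bigl(\|Dh\|+\|h\|_{s\ge s_*}\bigr).
\]
\end{lemma}

\begin{proof}
Take $\delta=1/2$ and $s_*\le s_{1/2}$, and let $J$ be the sum in parentheses. Put $\ell=\ell(h)$ and $h_0=h-\ell\cdot e$, so that $Dh_0=Dh$ and $\ell(h_0)=0$. Lemma \ref{lem:ring}, applied to $\chi(s/r_0)h_0$, gives
\[
\|\varpi h_0/\varrho\|_{s\le r_0}\le C_1(J+|\ell|),
\]
with $C_1$ independent of $s_*$. By \eqref{eq:e}, the limit of $|\ell\cdot e|$ as $N\to\infty$ is at least $c|\ell|/(s\log^2s)$ for small $s$. We can therefore fix $s_*$ so that $\|\varpi\,\ell\cdot e/\varrho\|_{s_*\le s\le r_0}\ge2C_1|\ell|$ for large $N$. The triangle inequality on this region yields $|\ell|\le CJ$. Since $\varpi/\varrho\ge c$ and $\|e_j\|\le C$, the lemma follows.
\end{proof}

We now restore the dependence on $y$. Let $\mathcal Z$ be the space of pairs $\zeta=(\zeta_1,\zeta_2)$ of real trigonometric polynomials of period $T$ and degree at most $N$, with $\zeta_1$ even and $\zeta_2$ odd. To $\zeta\in\mathcal Z$ we associate the invariant vector field
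\[
Z_\zeta=\sum_{j,m}\widehat\zeta_j(m)\varphi_mY_j,\qquad
\varphi_m=e^{2\pi\sqrt{-1}\,my/T}\chi\bigl(\la m\ra s/r_0\bigr),\quad\la m\ra=1+|m| .
\]
The cutoffs equal $1$ on the support of $k_j$, so $\ell(\Lie_{Z_\zeta}g_0)=\zeta$. We claim that
\begin{align}
\|Z_\zeta\|_E&\lessapprox\|\zeta\|_{L^2},\label{eq:Z0}\\
\|\cD\Lie_{Z_\zeta}g_0\|+\|\Div Z_\zeta\|_E+\|\nabla^*\nabla Z_\zeta\|_{4,1}&\lessapprox\|\zeta\|_{H^1}.\label{eq:Z1}
\end{align}
By Parseval's identity it suffices to consider one mode. The support of $\varphi_m$ has measure $\lessapprox\la m\ra^{-2}$, and on it $\varrho\lessapprox\la m\ra^{-1}$ and $|\nabla^i\varphi_m|\lessapprox\la m\ra^i$. Also $\|1/\varrho\|_\cT\lessapprox1$, and $\varrho\gtrapprox\la m\ra^{-1}$ where the cutoff is not constant. These bounds give \eqref{eq:Z0} and the estimate for $\nabla_y\Lie_{Z_\zeta}g_0$. The remaining estimates follow because $De_j$, $\Div Y_j$, $\nabla^*\nabla Y_j$, and $\nabla_yY_j$ all vanish.

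Given $h$ on $M$, let $\zeta(h)\in\mathcal Z$ be the truncation of the Fourier series of $\ell(h)$, and put
\[
\Pi h=\Lie_{Z_{\zeta(h)}}g_0 .
\]
This is a projection onto a space of Lie derivatives. Let $\|h\|_*$ denote the norm $\|h\|_E$ restricted to the complement of $\{s<s_*\}$.

\begin{lemma}\label{lem:gauge}
$\|h-\Pi h\|_E+\|\zeta(h)\|_{H^1}\lessapprox\|\cD h\|_\cT+\|h\|_*$.
\end{lemma}

\begin{proof}
Call the right side $J$. By Lemma \ref{lem:L2}, $\|h\|_\cT\le CJ$, and hence $\|\zeta(h)\|_{H^1}\lessapprox\|h\|_\cT+\|\nabla_yh\|_\cT\lessapprox J$. By \eqref{eq:Z0} and \eqref{eq:Z1}, the tensor $h_1=\chi(s/2r_0)(h-\Pi h)$ satisfies $\|\cD h_1\|+\|h_1\|\lessapprox J$.

Split $h_1$ according to the spectrum of $\nabla_y$. The part with frequencies at most $2\pi N/T$ has $\ell=0$ on every slice, so Lemma \ref{lem:ring} applies to it for every $\delta$. The remaining part $h_2$ satisfies $\|h_2/\varrho\|\lessapprox N\|h_2\|\le C\|\nabla_yh_2\|$. Thus $\|h_1/\varrho\|\lessapprox J$. Finally, \eqref{eq:weitz} gives $\|\nabla h_1\|^2\le\|\cD h_1\|^2+C\|h_1/\varrho\|^2$.
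\end{proof}

\section{The linearized equation}\label{sec:linear}

There will be two obstructions, corresponding to rescaling the Gibbons--Hawking space and to changing the radius of the loop. The function $u=2\eps\bigl(\sum_l|x-p_l|+4|x|\bigr)$ is smooth at the nuts and satisfies $\Delta_{g_V}u=4$. As in \cite{BH}, consider
\[
o=\nabla^2u-g_V .
\]
By \eqref{eq:hess}, $Do=0$, and the $1$-forms of $o$ are a multiple of
\begin{equation}\label{eq:o}
d(u_i/V),\qquad u_i=\sum_l\frac{\eps\,(p_l)_i}{|x-p_l|}.
\end{equation}
Hence $o=O(\varrho^{-4})$ at infinity, and $o=O(1)$ where $|x|\ge R\eps$ and $s\ge s_*$. Outside the cores of the strings we regard $o$ as a tensor on $M$, by writing $\Theta$ for $\theta$. Let $\chi_0\ge0$ be a nonzero smooth function of $|x|$ supported in $[2,3]$, and set
\[
\psi_0=\chi_0\,o,\qquad\psi_1=\chi(2r/\eps)\nabla^2\xi_1 .
\]
Here and below, the gradient and Hessian of $\xi_i$ are those of $g_\gamma$. Let $\mathcal H$ be the space of symmetric $2$-tensors with $\|h\|_E<\infty$ and $\la h,\psi_0\ra=\la h,\psi_1\ra=0$. Let $Q(h)=\la Lh,h\ra$ be the quadratic form of the Lichnerowicz Laplacian of $g_0$.

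Choose logarithmic cutoffs with $\eta^2+\eta_1^2=1$ and $\nabla\eta,\nabla\eta_1=O(1/\Lambda\varrho)$, such that $\eta_1$ is supported where $\varrho\le\eps^{1/3}$ near the strings and equals $1$ where $\varrho\le\eps^{2/3}$ near them.

We will take limits as $N\to\infty$ in the following sense. Off $\Sigma$ and the strings, tensors are described by their components in the coframe $(dx,dy,\Theta)$. With the fibers unwrapped, $g_0$ converges locally smoothly to $g_\infty=dy^2+g_{V_\infty}$. Our measure, lifted to $P$ and pushed down to the base, converges to $4\pi V_\infty\,dx\,dy$.

\begin{lemma}\label{lem:coercive}
For $h\in\mathcal H$, we have $\|h\|_*^2+\|\cD h\|_\cT^2\le CQ(h)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $N\to\infty$ and $(a,T)$ convergent, along which the left side is $1$ and $\limsup Q(h)\le0$. Integration by parts gives
\[
Q(h)=Q(\eta h)+Q(\eta_1h)+o(1).
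\]

We first show that $Q(\eta_1h)\ge c\|\eta_1h\|_E^2$. By \eqref{eq:mod} we may compute with $g_{\mathrm{mod}}$. Near the axis, we apply Lemma \ref{lem:model} on each slice. Near the loop, consider the integrals of $\la h,\chi(2r/\eps)\nabla^2\xi_i\ra$ over the slices $\phi=\text{const}$. These three functions of $\phi$ have period $2\pi\eps$. They have mean zero, by the constraint, by $\iota$, and by $\sigma$, respectively. By the Poincar\'e inequality, the corresponding terms in Lemma \ref{lem:model}, rescaled to size $\eps$, are bounded by the square norm of the derivative of $\eta_1h$ along the loop. That square norm is part of $Q(\eta_1h)$, by \eqref{eq:weitz}.

On the support of $\eta$, define $\cD$ by the formulas of Section \ref{sec:models} with $\Theta$ for $\theta$. By \eqref{eq:bg}, $Q(\eta h)=\|\cD(\eta h)\|^2+o(1)$. It follows that
\begin{equation}\label{eq:small}
\|\eta_1h\|_E\to0,\qquad\|\cD(\eta h)\|\to0 .
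\end{equation}

By Lemma \ref{lem:L2}, $\|h\|_\cT\le C$. So $h$ is bounded in $H^1$ over compact subsets of the base that avoid $\Sigma$ and the strings. Since the fibers shrink, a subsequence converges in $L^2$ over such sets to a fiber-invariant tensor $h_\infty$ with $\cD h_\infty=0$. This limit is square integrable near $\Sigma$, and $h_\infty/\varrho$ is square integrable elsewhere. It is independent of $y$, and its part $h_\infty'$ is parallel and hence zero.

By \eqref{eq:alpha}, the $1$-forms of $h_\infty$ satisfy
\[
d\alpha_i=0,\qquad\Div(V_\infty^2\alpha_i)=0 .
\]
These equations hold across the origin, since $\alpha_i/|x|\in L^2$ there. The period of $\alpha_i$ around $\Sigma$ is zero, since $\alpha_i\in L^2$ near $\Sigma$. Thus $\alpha_i=d(f_i/V_\infty)$, where $f_i$ is harmonic on $\R^3\setminus\Sigma$ and $f_i(0)=0$. At infinity $\int|\alpha_i|^2|x|^{-2}dx<\infty$, so interior estimates give $|\alpha_i|\le C|x|^{-1/2}$ and therefore $f_i\to0$. Near $\Sigma$ we have $f_i/V_\infty\in H^1$, so $f_i\in L^2$. The distribution $\Delta f_i$ is then supported on $\Sigma$ and lies in $H^{-2}$, so it involves no normal derivatives.

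The vector field $(f_1,f_2,f_3)$ is invariant under all rotations about the $x_3$-axis and under reflection in $x_2$. Its Laplacian is therefore arclength on $\Sigma$ times a constant combination of the radial and vertical unit vectors. The vertical term contributes a multiple of $V_\infty$ to $f_3$, and nothing to $\alpha_3$. The radial term contributes a multiple of $\lim u_i$ to $f_i$. By \eqref{eq:o}, $h_\infty$ is a multiple of $\lim o$, and the constraint $\la h,\psi_0\ra=0$ gives $h_\infty=0$.

Let $h_1=(1-\chi(2s/s_*))\eta h$. Then $\|\cD h_1\|\to0$, so
\[
\|\nabla h_1\|^2\le C\int|\Rm|\,|h_1|^2+o(1).
\]
We have $\varrho^2|\Rm|\le C(\varrho+\eps/\varrho)$ near the strings, and $\varrho^2|\Rm|\to0$ uniformly at infinity. Since $h_\infty=0$, the integral tends to zero. Lemma \ref{lem:hardy}(b) gives $\|h_1\|_E\to0$. Together with \eqref{eq:small}, this contradicts the normalization.
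\end{proof}

Write $\overline h=h-\frac12(\tr h)g_0$, and let $\mathsf Bh=-\Div\overline h$, regarded as a vector field. We recall the standard identities
\begin{equation}\label{eq:lin}
Lh=2\Ric'(h)+\Lie_{\mathsf Bh}g_0,\qquad
\mathsf B\Lie_Yg_0=\nabla^*\nabla Y-\Ric(Y),
\end{equation}
where $\Ric'$ is the linearization of the Ricci tensor at $g_0$.

\begin{theorem}\label{thm:linear}
If $\beta$ is small enough, then to each symmetric $2$-tensor $f$ with $\|f\|_{3,2}<\infty$ we can assign linearly a tensor $h$, elements $\zeta,\lambda\in\mathcal Z$, and numbers $\mu_0,\mu_1$ with the following properties. Put $\widehat h=h+\Lie_{Z_\zeta}g_0$ and $W=\mathsf B\widehat h$. Then
\begin{gather}
L\widehat h=2\Ric'(h)+\Lie_Wg_0=f-\lambda\cdot k+\mu_0\psi_0+\mu_1\psi_1,\label{eq:solve}\\
\la\lambda\cdot k,q\ra=\la f,\overline{\Pi q}\ra\quad\text{for all }q,\label{eq:lambda}\\
\|h\|_{5,0}+\|W\|_{4,1}\lessapprox\|f\|_{3,2}.\label{eq:est}
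\end{gather}
\end{theorem}

\begin{proof}
The right side of \eqref{eq:lambda} depends on $q$ only through $\zeta(q)$, and the left side equals $\sum_j(e_j,k_j)\int\lambda_j\zeta_j(q)\,dy$. So \eqref{eq:lambda} determines $\lambda$. By \eqref{eq:Z0}, $\|\lambda\|_{L^2}\lessapprox\|f\|_\cT\lessapprox\eps^{-1}\|f\|_{0,2}$. Since $\varrho\le C\eps$ on the support of $k$ and $\lambda$ has degree at most $N$, it follows that $\|\lambda\cdot k\|_{3,2}\lessapprox\|f\|_{0,2}$.

Note that $\overline{\Lie_Zg_0}=\Lie_Zg_0-(\Div Z)g_0$. Thus Lemmas \ref{lem:gauge} and \ref{lem:coercive}, with \eqref{eq:Z1}, give
\begin{equation}\label{eq:key}
\|q-\overline{\Pi q}\|_E+\|q-\Pi q\|_E+\|\zeta(q)\|_{H^1}\lessapprox Q(q)^{1/2},\qquad q\in\mathcal H .
\end{equation}
In particular $Q$ is coercive on $\mathcal H$ for each large $N$. Hence there is a unique $\widehat h\in\mathcal H$ with
\[
\la L\widehat h,q\ra=\la f-\lambda\cdot k,q\ra=\la f,q-\overline{\Pi q}\ra,\qquad q\in\mathcal H .
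\]
Set $\zeta=\zeta(\widehat h)$ and $h=\widehat h-\Pi\widehat h$. Because $g_0$ is Ricci-flat in $\cT$, we have $\Ric'(\Pi\widehat h)=0$. This proves \eqref{eq:solve}, with the $\mu_i$ as Lagrange multipliers.

The weight $w$ is constant on the support of each $\psi_i$ and equals $1$ on $\cT$. Taking $q=w^2\widehat h$, we get
\[
Q(w\widehat h)-\bigl\||\nabla w|\widehat h\bigr\|^2=\la wf,w\widehat h-\overline{\Pi(w\widehat h)}\ra .
\]
By Lemma \ref{lem:coercive}, the subtracted term is at most $C\beta^2Q(w\widehat h)$. We fix $\beta$, independently of $N$, so that $C\beta^2\le1/2$. Then \eqref{eq:key} gives
\[
\|h\|_{0,0}+\|\zeta\|_{H^1}\lessapprox\|f\|_{0,2}.
\]

Pairing \eqref{eq:solve} with $\psi_i$ shows that $\|\mu_i\psi_i\|_{3,2}\le C(\|f\|_{0,2}+\|h\|_{0,0})$. By \eqref{eq:lin}, $L\Pi\widehat h=\Lie_{\nabla^*\nabla Z_\zeta}g_0$, which is controlled by \eqref{eq:Z1}. Hence $\|Lh\|_{3,2}\lessapprox\|f\|_{3,2}$, and interior estimates at scale $\varrho$ bound $\|h\|_{5,0}$. Finally $W=\mathsf Bh+\nabla^*\nabla Z_\zeta$, so \eqref{eq:Z1} gives \eqref{eq:est}.
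\end{proof}

\section{The gauged Einstein equation}

We treat the gauge field $W$ as a separate unknown, so that only $h$, and not $\widehat h$, is added to the metric. Put
\[
\mathcal N(h,W)=2\Ric(g_0+h)-2\Ric(g_0)-2\Ric'(h)+\Lie_Wh .
\]

\begin{lemma}\label{lem:nonlinear}
There is a tensor $f$ whose associated data in Theorem \ref{thm:linear} satisfy $f=-2\Ric(g_0)-\mathcal N(h,W)$ and
\begin{equation}\label{eq:size}
\|h\|_{5,0}+\|W\|_{4,1}\lessapprox\eps,\qquad
\sum_{j\le2}\varrho^j|\nabla^jh|\lessapprox\eps^\beta,\qquad
\|\mathcal N\|_{3,2}\lessapprox\eps^{1+\beta}.
\end{equation}
The metric $g=g_0+h$ is smooth and solves
\begin{equation}\label{eq:gauged}
2\Ric(g)+\Lie_Wg=-\lambda\cdot k+\mu_0\psi_0+\mu_1\psi_1 .
\end{equation}
For fixed $N$, the numbers $\mu_0,\mu_1$ depend continuously on $(a,T)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:ric} gives $\|\Ric(g_0)\|_{3,2}\le C_0\eps$. Each term of $\mathcal N$ and of its first three derivatives is at least quadratic in $(h,W)$. All its factors except at most one are among $h,\nabla h,\nabla^2h,W,\nabla W$, and these are bounded pointwise by Lemma \ref{lem:hardy}(c). By \eqref{eq:est}, the map $f\mapsto-2\Ric(g_0)-\mathcal N(h,W)$ therefore has Lipschitz constant $\lessapprox\eps^{\beta-1}\cdot\eps$ on the ball $\|f\|_{3,2}\le4C_0\eps$. It is a contraction of this ball, and its fixed point satisfies \eqref{eq:size} and \eqref{eq:gauged}.

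Since $W=\mathsf Bh+\nabla^*\nabla Z_\zeta$ and $h$ is small, \eqref{eq:gauged} is a quasilinear elliptic system for $h\in C^{2,1/2}_{\mathrm{loc}}$ with smooth data. So $h$ is smooth.

For nearby parameters, identify the manifolds by equivariant diffeomorphisms that only rescale $y$ in the outer region. The metrics, the constraints, and the projection $\Pi$ then vary continuously. So do the solution operator of Theorem \ref{thm:linear} and the fixed point.
\end{proof}

The next lemma shows that $\lambda$ is not a further obstruction.

\begin{lemma}\label{lem:bianchi}
If $\mu_0=\mu_1=0$, then $\Ric(g)=0$.
\end{lemma}

\begin{proof}
Let $J=\|\nabla W\|+\|\lambda\|_{L^2}$. By the Bianchi identity, the Einstein tensor of $g$ is $L^2(g)$-orthogonal to $\Lie_Yg$ whenever $\|Y\|_E<\infty$. We insert \eqref{eq:gauged} in this identity and replace $g$ by $g_0$. The errors are controlled by \eqref{eq:size} and Lemma \ref{lem:hardy}(b), and $k$ is trace-free, so
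\begin{equation}\label{eq:bi}
\bigl|\la\overline{\Lie_Wg_0}+\lambda\cdot k,\Lie_Yg_0\ra\bigr|\lessapprox\eps^\beta J\|\nabla Y\| .
\end{equation}

Let $q=\Lie_{Z_\lambda}g_0$, so that $\Pi q=q$. By \eqref{eq:solve} and \eqref{eq:lambda}, $\la L\widehat h,\overline q\ra=0$. Also $\overline{\Ric'(h)}$ is divergence-free in $\cT$, where $g_0$ is Ricci-flat. Hence $\la\overline{\Lie_Wg_0},q\ra=0$. On the other hand $\la\lambda\cdot k,q\ra\gtrapprox\|\lambda\|_{L^2}^2$. Taking $Y=Z_\lambda$ in \eqref{eq:bi} and using \eqref{eq:Z0}, we obtain $\|\lambda\|_{L^2}\lessapprox\eps^\beta J$.

Next take $Y=W$. By \eqref{eq:lin} and Lemmas \ref{lem:ric} and \ref{lem:hardy}(b),
\[
\la\overline{\Lie_Wg_0},\Lie_Wg_0\ra=2\|\nabla W\|^2-2\la\Ric(g_0)W,W\ra\ge\|\nabla W\|^2 .
\]
Thus $\|\nabla W\|\lessapprox\|\lambda\|_{L^2}+\eps^\beta J$. Altogether $J\lessapprox\eps^\beta J$, so $J=0$. Then $W$ and $\lambda$ vanish, and \eqref{eq:gauged} says that $\Ric(g)=0$.
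\end{proof}

\section{The balancing conditions}

It remains to compute $\mu_0$ and $\mu_1$. Let $G=\overline{\Ric(g_0)}$. By Lemma \ref{lem:ric}, $\eps^{-1}|G|\le C\varrho^{-2}$ on the support of $G$, and this bound is uniformly integrable. Off the strings, $\eps^{-1}G$ converges to a tensor $G_1$, identified in the next proof. For a fiber-invariant metric over $\{|x|<1\}\times(\R/T\Z)$, define
\[
\mathcal A=\int_\gamma|K|^2\,dl-8\int_{\mathrm{axis}}|K|^2\,dl,
\]
where $dl$ is arclength for the quotient metric. At $g_\infty$ we have $\mathcal A=F(a)-8T$. Let $\mathcal A'(b)$ be the derivative of $\mathcal A$ at $g_\infty$ in the direction $b$.

\begin{lemma}\label{lem:action}
Suppose $b$ is a smooth fiber-invariant solution of the linearized Einstein equation of $g_\infty$ over $\{|x|<1\}\times(\R/T\Z)$, even under $y\mapsto-y$. Then
\[
\int\la G_1,b\ra\,4\pi V_\infty\,dx\,dy=16\pi^2\mathcal A'(b).
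\]
\end{lemma}

\begin{proof}
Locally off the strings, $g_0=dy^2+g_V+\eps(h_++h_-+o(1))$, where
\begin{align*}
h_+&=-\frac{8\chi(|x|/r_0)}{|x|}\bigl(|dx|^2-V_\infty^{-2}\theta^2\bigr)
+\frac{\chi(r/r_0)}{\sqrt v\,r}\bigl(|d\xi|^2-V_\infty^{-1}\theta^2\bigr),\\
h_-&=2V_\infty^{-1}\theta\,A_\Phi,\qquad dA_\Phi=\Phi .
\end{align*}
Hence $G_1=G'(h_+)+G'(h_-)$, with $G'$ the linearized Einstein tensor at $g_\infty$. A change of the primitive $A_\Phi$ changes $h_-$ by a Lie derivative, so $G'(h_-)$ depends only on $\Phi$, and linearly. It is therefore odd under $y\mapsto-y$, and contributes nothing to the integral.

The operator $G'$ is formally self-adjoint and $G'(b)=0$. By Green's formula, the contribution of $h_+$ is a limit of integrals over the boundaries of thin tubes around the strings. Only the leading singularity of $h_+$ and the value of $b$ on the string affect the limit, so we can compute it in flat space. Let $\vartheta_0$ and $\vartheta_1$ be unit covectors along the fiber and the string, and let $\xi$ denote orthonormal coordinates normal to both. The leading term is
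\[
h_\circ=\frac m{|\xi|}\bigl(|d\xi|^2-\vartheta_0^2\bigr),
\]
with $m=v^{-1/2}=|K|$ on the loop and $m=-8=-8|K|$ on the axis. Its trace reversal $-m|\xi|^{-1}(2\vartheta_0^2+\vartheta_1^2)$ is divergence-free. Thus, as a distribution,
\[
G'(h_\circ)=-\tfrac12\Delta\overline{h_\circ}=-2\pi m\,\delta(\xi)\,(2\vartheta_0^2+\vartheta_1^2).
\]
The full distribution $G'(h_+)$ pairs to zero with $b$, so the integral we want is minus the contribution of these delta terms. The normalized length of a fiber is $4\pi|K|$. The integral is therefore the sum over the two strings of
\[
8\pi^2\int m|K|\,(2b_{00}+b_{11})\,dl .
\]
Since the variation of $|K|^2dl$ is $(b_{00}+\frac12b_{11})|K|^2dl$, this equals $16\pi^2\mathcal A'(b)$.
\end{proof}

\begin{lemma}\label{lem:balance}
There are positive numbers $m_0,m_1$, depending on $(N,a,T)$, and a continuous function $c(a)$ on $(0,1)$ such that, uniformly on $\mathcal R$ as $N\to\infty$,
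\[
m_0\mu_0\to8T-\tfrac32F(a)+c(a)F'(a),\qquad m_1\mu_1\to-F'(a).
\]
\end{lemma}

\begin{proof}
Pair \eqref{eq:solve} with $\tau_0=\eta o$. Using \eqref{eq:lambda}, we get
\[
\mu_0\la\psi_0,\tau_0\ra=\la\widehat h,L\tau_0\ra-\la f,\tau_0-\overline{\Pi\tau_0}\ra .
\]
The tensor $L\tau_0$ vanishes in the outer region. It is $O(\varrho^{-2})$ on the support of $\eta_1$, and $O(\eps\varrho^{-3})$ elsewhere by \eqref{eq:bg}. So $\|\varrho L\tau_0\|\le C\eps^{1/6}$, and the first term on the right is $o(\eps)$. Lemma \ref{lem:gauge} and \eqref{eq:Z1} give $\|\tau_0-\overline{\Pi\tau_0}\|_E\lessapprox1$, so by \eqref{eq:size} the part $\mathcal N$ of $f$ also contributes $o(\eps)$. Since $\Ric(g_0)$ vanishes in $\cT$ and $\tr\tau_0\to0$, we conclude that
\[
\mu_0\la\psi_0,\tau_0\ra=2\la G,\tau_0\ra+o(\eps).
\]
By uniform integrability and Lemma \ref{lem:action}, $\eps^{-1}\la G,\tau_0\ra$ tends to a fixed positive multiple of $\mathcal A'(\nabla^2u_\infty-g_{V_\infty})$, where $u_\infty=\lim u$. The field $\nabla u_\infty$ vanishes on the axis and is radial on $\gamma$, so $\mathcal A'(\nabla^2u_\infty)=c(a)F'(a)$. Multiplying $g_{V_\infty}$ by a constant $\kappa$, with $dy^2$ fixed, changes $\mathcal A$ to $\kappa^{3/2}F(a)-8\kappa T$. Hence $\mathcal A'(g_{V_\infty})=\frac32F(a)-8T$. As $\la\psi_0,\tau_0\ra>0$, this proves the first limit.

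Next pair \eqref{eq:solve} with $\tau_1=\chi(2r/r_0)\nabla^2\xi_1$:
\[
\mu_1\la\psi_1,\tau_1\ra=\la h,L\tau_1\ra+\la\mathcal N,\tau_1\ra+2\la\Ric(g_0),\tau_1\ra .
\]
We have $\tau_1=O(\eps\varrho^{-2})$. By \eqref{eq:mod}, $L\tau_1=O(\eps\varrho^{-3})$ and $\tr\tau_1=O(\eps/\varrho)$. Thus $\|\varrho L\tau_1\|\le C\eps^{1/2}$, and the first term is $o(\eps)$. Since $\mathcal N$ is quadratic, \eqref{eq:size} gives $\int w^2|\mathcal N|\lessapprox\eps^2$, while $w^{-2}|\tau_1|\le C\eps^{2\beta-1}$. So the second term is $o(\eps)$ as well. The third is $2\la G,\tau_1\ra+o(\eps)$.

Let $Y=\chi(2r/r_0)\nabla\xi_1$. By \eqref{eq:mod}, the tensor $b_N=\Lie_Yg_0-2\tau_1$ is uniformly bounded. Off $\gamma$ it converges to $b=\Lie_{Y_\infty}g_\infty$, where $Y_\infty$ is the lift of $\chi(2r/r_0)\partial_{\xi_1}$ that is horizontal for $\theta-A$. This $b$ satisfies the hypotheses of Lemma \ref{lem:action}, and $\mathcal A'(b)=v^{-1/2}F'(a)$. The Bianchi identity gives $2\la G,\tau_1\ra=-\la G,b_N\ra$. As $\la\psi_1,\tau_1\ra>0$, the second limit follows.
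\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Recall that $F'(a_*)=0$ and $\frac32F(a_*)=8T_*$. We take $a_0$ so small that $8T-\frac32F+cF'$ is negative on the side $T=T_*/2$ of $\mathcal R$ and positive on the side $T=2T_*$. The function $F'$ has opposite signs on the other two sides. By Lemma \ref{lem:balance}, for a fixed large $N$ the continuous functions $\mu_0$ and $\mu_1$ have opposite signs on the respective pairs of sides. By the Poincar\'e--Miranda theorem they have a common zero. For these parameters $g$ is Ricci-flat, by Lemma \ref{lem:bianchi}.

Lift $g$ to $\widetilde M$; then (c) holds by construction. By \eqref{eq:size}, $g$ is uniformly equivalent to $g_0$ and has bounded curvature. In particular it is complete. The part of $(\widetilde M,g_0)$ where $|x|\ge2$ is the product of $\R$ with a four-dimensional ALE end, because $V=(1+4\eps)/|x|+O(|x|^{-3})$. So $g_0$ and $g$ have Euclidean volume growth, which proves (a). Property (b) is Lemma \ref{lem:top}, and it rules out finite topological type.

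For $n>5$, take $\widetilde M\times\R^{n-5}$. For $n\le3$ a Ricci-flat metric is flat, and for $n=4$ a complete Ricci-flat manifold of Euclidean volume growth is ALE \cite{CN}. In these cases the topological type is finite.
\end{proof}

\end{document}
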